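\documentclass[12pt]{article}

\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm,a4wide,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\Cs}{{\cstar-al\-ge\-bra}}
\newcommand{\sr}{\mathrm{sr}}
\newcommand{\rr}{\mathrm{rr}}
\newcommand{\Lg}{\mathrm{Lg}}
\newcommand{\mdim}{\mathrm{mdim}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cU}{\mathcal U}

\title{The stable rank of \Cs s of homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the simple \Cs{} of a minimal homeomorphism twisted by a line bundle always has finite stable rank, and that every finite value occurs. The stable rank is at most two plus the integer part of half the mean dimension, and this bound is attained. We also construct a homeomorphism without periodic points whose ordinary crossed product has infinite stable rank and infinite real rank, and is not finitely generated.
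\end{abstract}

\noindent Crossed products by the integers were among the first \Cs s whose stable rank was studied. Rieffel proved in \cite{Rieffel} that $\sr(A\rtimes\Z)\le \sr(A)+1$, which bounds the stable rank of $C(X)\rtimes\Z$ in terms of the dimension of $X$. Later results suggested that the dimension plays no role when there are no periodic points. After work of Putnam \cite{Putnam} and of Archey and Phillips \cite{AP}, it was proved by Alboiu and Lutley \cite{AL} that the crossed product of every minimal homeomorphism of an infinite compact metrizable space has stable rank one; see \cite{LN} for $\Z^d$-actions. This includes the examples of Giol and Kerr \cite{GK}, for which strict comparison fails. Simple stably finite \Cs s of higher stable rank do exist, by the inductive limit construction of Villadsen \cite{Villadsen}, but his phenomenon has not been expected to occur in crossed products, cf.\ \cite[\S 6.3]{Gardella}.

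We show here that it does occur for a single homeomorphism, in two different ways. The first is to twist a minimal homeomorphism by a line bundle. The resulting simple \Cs{} has stable rank one if the space is finite dimensional \cite{AAF}, and more generally if the homeomorphism has the small boundary property, by \cite{FJS} and \cite{Rordam}. In Theorem~\ref{th:main} we determine the possible stable ranks in general: they are exactly the positive integers. We also find a bound in terms of the mean dimension, which is attained at every value from two on. The second way is to drop minimality. We produce a free action of $\Z$ whose ordinary crossed product has infinite stable rank and infinite real rank.

Both lower bounds come from following a single vector through a family of representations. In the twisted case the obstruction is an Euler class, as in \cite{Villadsen}, and the system is a subshift of the kind used in \cite{LW} and \cite{GK}. The new point is that the twist accumulates along an orbit, so that the Euler class survives the freezing of coordinates which minimality demands. In the untwisted case we use a variant of the systems without the marker property found by Tsukamoto, Tsutaya and Yoshinaga \cite{TTY}; see also \cite{Shi}. The obstruction is then a Borsuk--Ulam theorem whose strength grows linearly with the period.

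We begin with the definitions. For a unital \Cs{} $A$, let $\Lg_n(A)$ be the open set of columns $b\in A^n$ such that $b^*b$ is invertible. Then $\sr(A)\le n$ if $\Lg_n(A)$ is dense in $A^n$, and $\rr(A)<n$ if every $n$-tuple of self-adjoint elements is a limit of such tuples from $\Lg_n(A)$. Neither rank increases on passing to a quotient. We shall use that
\begin{equation}\label{eq:ranks}
\sr(M_N(A))=\Big\lceil \frac{\sr(A)-1}{N}\Big\rceil+1, \qquad \rr(A)\le 2\,\sr(A)-1,
\end{equation}
see \cite[Theorem 6.1]{Rieffel} and \cite[Proposition 1.2]{BP}.

Let $\alpha$ be a homeomorphism of a compact metrizable space $X$, and let $L$ be a Hermitian line bundle over $X$. Put $L_0(x)=\CC$, and for $j\ge1$ put
\[
L_j(x)=L(x)\otimes L(\alpha x)\otimes\cdots\otimes L(\alpha^{j-1}x), \qquad L_{-j}(x)=L_j(\alpha^{-j}x)^*.
\]
There are canonical identifications $L_{j+k}(x)=L_j(x)\otimes L_k(\alpha^jx)$. A continuous section $s$ of $L_k$ acts on each of the Hilbert spaces $H_x=\bigoplus_{j\in\Z}L_j(x)$, by sending $\xi\in L_j(x)$ to $\xi\otimes s(\alpha^jx)\in L_{j+k}(x)$. A sum of such fields of operators with $|k|\le M$ is said to have \emph{width} $M$. The fields of finite width form a $*$-algebra, and we denote its closure in $\prod_{x\in X}B(H_x)$ by $A(\alpha,L)$. By the gauge-invariant uniqueness theorem this is the Cuntz--Pimsner algebra of \cite{AAF}, and it is $C(X)\rtimes_\alpha\Z$ when $L$ is trivial. If $X$ is infinite and $\alpha$ is minimal, then $A(\alpha,L)$ is simple, nuclear and stably finite \cite{AAF}.

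A column $b\in A(\alpha,L)^n$ is a field of operators $b(x)\colon H_x\to H_x^n$, and it belongs to $\Lg_n$ precisely when these operators are uniformly bounded below. Tensoring with $L_j(x)$ identifies $H_{\alpha^jx}$ with $H_x$, shifts the index by $j$, and carries $b(\alpha^jx)$ to $b(x)$. Intervals used as index sets are intervals of integers. For $I\subseteq\Z$ we write $H_x^I=\bigoplus_{j\in I}L_j(x)$, and $\xi|_I$ for the component of $\xi$ in $H_x^I$, or in $(H_x^I)^n$. For $Y\subseteq X$ and $\xi\in H_x$ we write $\xi|_Y$ for $\xi|_{\{j\,:\,\alpha^jx\in Y\}}$.

The mean dimension of $\alpha$ is
\[
\mdim(\alpha)=\sup_{\cU}\lim_{N\to\infty}\frac1N\,\mathcal D\big(\cU\vee\alpha^{-1}\cU\vee\cdots\vee\alpha^{-N+1}\cU\big),
\]
where $\cU$ runs over the finite open covers of $X$, and $\mathcal D$ is the least dimension of the nerve of a finite open refinement. It is subadditive on products, it satisfies $\mdim(\alpha^N)=N\,\mdim(\alpha)$, and it is at most $\dim Q$ for a subshift of $Q^\Z$; see \cite{LW}.

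By the \emph{tower of height $N$} over $(\alpha,L)$ we mean the space $X\times\{0,\dots,N-1\}$ with the homeomorphism which sends $(x,i)$ to $(x,i+1)$ for $i<N-1$ and $(x,N-1)$ to $(\alpha x,0)$. It carries the line bundle which is $L$ on the top level and trivial on the others. The corner of its \Cs{} corresponding to the bottom level is $A(\alpha,L)$, and the constant sections over the levels below the top generate matrix units. Hence the \Cs{} of the tower is $M_N(A(\alpha,L))$. The tower has mean dimension $\mdim(\alpha)/N$, and it is minimal if $\alpha$ is.

We prove the upper bounds first. A set $K\subseteq X$ is \emph{$N$-separated} if $K\cap\alpha^jK=\emptyset$ for $0<j<N$. A closed $N$-separated set $K$ has an \emph{$N$-cutoff}, that is, a continuous function $\chi\colon X\to[0,1]$ which equals $1$ on $K$ and has $N$-separated support. One says that $\alpha$ has the \emph{marker property} if for every $N$ some open $N$-separated set meets every orbit. Minimal homeomorphisms of infinite spaces have this property. The function $\varphi$ in the next proof is taken from Lindenstrauss \cite[Lemma 3.3]{Lindenstrauss}.

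\begin{lemma}\label{lm:marker}
Let $U\subseteq X$ be an open set which meets every orbit. There are a compact set $S\subseteq U$, an integer $G$ with $X=\bigcup_{0\le j\le G}\alpha^jS$, and two sequences $(K_N)_{N\ge1}$ and $(K_N')_{N\ge1}$ of closed sets, where $K_N$ and $K_N'$ are $N$-separated, with the following property.

Let $x\in X$, and let $I$ be an interval such that $\alpha^ix\notin S$ for all $i\in I$. Then for one of the two sequences, say $(K_N)$, and for every $N$, there is a residue class modulo $N$ such that $\alpha^jx\in K_N$ for all $j$ in this class with $[j,j+N)\subseteq I$.
\end{lemma}

\begin{proof}
By compactness there are $G$ and a continuous function $w\colon X\to[0,1]$, with support $S\subseteq U$, such that the sets $\alpha^j(w^{-1}(1))$, $0\le j\le G$, cover $X$. Put
\[
\varphi=\sum_{k\ge0}\ \prod_{i=0}^k(1-w\circ\alpha^{-i}).
\]
The terms with $k\ge G$ vanish, so $\varphi$ is continuous, and $\varphi=(1-w)(1+\varphi\circ\alpha^{-1})$. Let $K_N$ consist of those $x$ for which $\dist(\varphi(x),N\Z)\le1/4$ and $\varphi(\alpha^jx)=\varphi(x)+j$ for $0\le j<N$. Define $K_N'$ in the same way, using $\varphi-1/2$ in place of $\varphi$. These sets are closed and $N$-separated. For $x$ and $I$ as in the statement, the number $\varphi(\alpha^ix)-i$ does not depend on $i\in I$. It lies within $1/4$ of $\Z$ or of $\Z+1/2$, and the claim follows.
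\end{proof}

\noindent Our perturbations are built from \emph{blocks}. A block of size $N$ is a continuous bundle map $W(x)\colon H_x^{[0,N)}\to(H_x^{[0,N)})^n$ over $X$. For $\chi\in C(X)$ put
\[
W[\chi](x)=\sum_{j\in\Z}\chi(\alpha^jx)\,W(\alpha^jx),
\]
where the $j$th summand acts on $H_x^{[j,j+N)}$. This is an element of $A(\alpha,L)^n$ of finite width. If $\chi$ is an $N$-cutoff, then the non-zero summands act on disjoint intervals, so $\|W[\chi]\|\le\|W\|$.

Let $b\in A(\alpha,L)^n$ have width $M$, and let $N>2M$. Then $(b(x)\xi)|_{[M,N-M)}$ depends only on $\xi|_{[0,N)}$, and thus defines a bundle map
\[
T(x)\colon H_x^{[0,N)}\to\big(H_x^{[M,N-M)}\big)^n.
\]
We say that a block $W$ with the same domain and target as $T$ \emph{repairs} $b$ over a closed set $K$ if $T(x)+W(x)$ is injective for all $x\in K$. By compactness these maps are then bounded below by a constant $c>0$. If in addition $K$ is $N$-separated and $\chi$ is an $N$-cutoff for $K$, then summing over the disjoint intervals $[j,j+N)$ with $\alpha^jx\in K$ gives
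\begin{equation}\label{eq:repair}
c\,\big\|\xi|_Y\big\|\le\big\|(b+W[\chi])(x)\xi\big\|,\qquad Y=\bigcup_{0\le j<N}\alpha^jK,
\end{equation}
for all $x\in X$ and $\xi\in H_x$.

We shall use the following standard form of general position. For $k\le l$, the non-injective linear maps $\CC^k\to\CC^l$ form a subvariety of real codimension $2(l-k+1)$. Over a finite complex of smaller dimension, every map from a vector bundle of rank $k$ to one of rank $l$ can therefore be approximated by maps which are injective at every point.

\begin{lemma}\label{lm:repair}
Suppose that $\mdim(\alpha)<2(n-1)$. Let $b\in A(\alpha,L)^n$ have finite width, and let $\ep>0$. For all large $N$ there is a block $W$ of size $N$, with $\|W\|<\ep$, which repairs $b$ over $X$.
\end{lemma}

\begin{proof}
Let $b$ have width $M$, and embed $L$ isometrically in $X\times\CC^r$. The projection onto $L(x)$ and the finitely many sections which make up $b$ then form a continuous map $f$ from $X$ into a finite dimensional normed space. Let $\delta>0$, and let $\cU$ be a finite open cover on whose members $f$ varies by less than $\delta$. For all large $N$, the cover $\bigvee_{0\le j<N}\alpha^{-j}\cU$ has a finite open refinement whose nerve $\Delta$ satisfies
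\begin{equation}\label{eq:nerve}
\dim\Delta<2\big(n(N-2M)-N+1\big).
\end{equation}
Let $\kappa\colon X\to\Delta$ be given by a subordinate partition of unity. Choose a point $x_O$ in each member $O$ of the refinement. For $0\le j<N$, let $f_j$ be the map on $\Delta$ which is affine on simplices and takes the value $f(\alpha^jx_O)$ at the vertex $O$. Then $\|f_j(\kappa(x))-f(\alpha^jx)\|<\delta$, and all values of $f_j$ lie within $\delta$ of $f(X)$.

If $\delta$ is small, functional calculus turns the first component of $f_j$ into a projection of rank one, and hence into a line bundle $\ell_j$ over $\Delta$. Form the bundles $\ell_0\otimes\cdots\otimes\ell_{j-1}$, and compress the remaining components of the $f_j$ to the corresponding tensor products of the $\ell_i$ or of their duals. This produces a bundle map $\widetilde T$ over $\Delta$, in the same way as $T$ is produced from the maps $f\circ\alpha^j$.

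The normalized orthogonal projections $L(\alpha^jx)\to\ell_j(\kappa(x))$ are unitary, and they identify the domain and the target of $T(x)$ with those of $\widetilde T(\kappa(x))$. Each matrix entry involves at most $M$ of these lines. Corresponding entries of $T(x)$ and $\widetilde T(\kappa(x))$ therefore differ by at most a number $\gamma(\delta)$ which is independent of $N$ and tends to $0$ with $\delta$. Both maps have width $M$, so
\[
\|T(x)-\widetilde T(\kappa(x))\|\le n(2M+1)\gamma(\delta).
\]
We may assume that $\delta$ was chosen to make this less than $\ep/2$. By \eqref{eq:nerve} there is an everywhere injective bundle map $T'$ over $\Delta$ within $\ep/2$ of $\widetilde T$. Put $W=T'\circ\kappa-T$.
\end{proof}

\noindent To repair a column along entire orbits we apply the lemma three times. The cutoffs can only be chosen once the size of the last block is known, so we first adjoin them to the system as variables.

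\begin{proposition}\label{prop:mdim}
If $\alpha$ has the marker property and $\mdim(\alpha)<2(n-1)$, then $\sr(A(\alpha,L))\le n$ for every line bundle $L$.
\end{proposition}

\begin{proof}
Choose $N_0$ with $\mdim(\alpha)+3/N_0<2(n-1)$. Let $\Lambda$ be the compact space of triples of sequences in $[0,1]^\Z$, in each of which the non-zero terms are at least $N_0$ places apart. Any $N$ consecutive coordinates of $\Lambda$ range over a polyhedron of dimension at most $3(N/N_0+1)$, so the shift on $\Lambda$ has mean dimension at most $3/N_0$. Hence Lemma~\ref{lm:repair} applies to the product system $X\times\Lambda$ and the pullback of $L$. Let $\lambda_1,\lambda_2,\lambda_3\in C(X\times\Lambda)$ be the three coordinates of $\Lambda$ at time $0$.

Let $b_0\in A(\alpha,L)^n$ have finite width, regard it as a column over $X\times\Lambda$, and let $\ep>0$. For $i=1,2,3$ in turn, choose a block $W_i$ of size $N_i>2N_{i-1}$ which repairs $b_{i-1}$ over $X\times\Lambda$, with lower bound $c_i>0$, and put $b_i=b_{i-1}+W_i[\lambda_i]$. We can arrange that $\|W_i\|<\ep/3$, and that $\|W_i\|<c_j/8$ for $1\le j<i$.

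Apply Lemma~\ref{lm:marker} to an $N_3$-separated open set which meets every orbit, and put
\[
F_1=K_{N_1},\qquad F_2=K'_{N_2},\qquad F_3=\alpha^{-N_2}S,\qquad Y_i=\bigcup_{0\le j<N_i}\alpha^jF_i.
\]
If $\alpha^jx\in S$ for some $|j|\le N_2$, then $x\in Y_3$. Otherwise the lemma, with $I=[-N_2,N_2]$, shows that $x\in Y_1\cup Y_2$. Thus the sets $Y_i$ cover $X$.

Let $\chi_i$ be an $N_i$-cutoff for $F_i$. The map $x\mapsto\big(x,(\chi_i(\alpha^jx))_{i,j}\big)$ embeds $X$ equivariantly in $X\times\Lambda$, and it pulls $\lambda_i$ back to $\chi_i$. Restrict the $b_i$ and the $W_i$ along this map. We now have $b_i\in A(\alpha,L)^n$ and $\|b_i-b_{i-1}\|\le\|W_i\|$. Hence $\|b_3-b_0\|<\ep$, and $\|b_3-b_i\|\le c_i/4$ for $i=1,2$. By \eqref{eq:repair},
\[
\|\xi\|\le\sum_{i=1}^3\big\|\xi|_{Y_i}\big\|\le\sum_{i=1}^3c_i^{-1}\|b_i(x)\xi\|\le\Big(\sum_{i=1}^3c_i^{-1}\Big)\|b_3(x)\xi\|+\frac12\|\xi\|
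\]
for all $x\in X$ and $\xi\in H_x$. Therefore $b_3\in\Lg_n(A(\alpha,L))$.
\end{proof}

\noindent For a minimal homeomorphism the stable rank is finite even when the mean dimension is not. The idea is to repair a column near one point, and then to recover $\xi$ from left to right by means of a triangular perturbation. Triangular forms also underlie the proofs of stable rank one in \cite{EHT} and \cite{AL}. Note that every line bundle over $X$ embeds in $X\times\CC^r$ for some $r$.

\begin{proposition}\label{prop:finite}
Let $\alpha$ be a minimal homeomorphism of an infinite space $X$, and let $L$ be a line subbundle of $X\times\CC^r$. Then $\sr(A(\alpha,L))\le4r+2$.
\end{proposition}

\begin{proof}
Let $b=(b',b'',b''')$ be a column of width $M\ge1$, whose three parts have $2r$, $2r$ and $2$ entries. Let $\ep>0$, and put $N=2rM$. The bundles $L_j$, $0\le j<2N$, are pulled back from $(\CP^{r-1})^{2N}$, which has dimension $4(r-1)N<2\big(2r(N-M)-N+1\big)$. By general position there is an everywhere injective bundle map
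\[
V(x)\colon H_x^{[N,2N)}\to\big(H_x^{[0,N-M)}\big)^{2r}
\]
with $\|V\|<\ep$. We regard $V$ as a block of size $2N$.

Fix $x_0\in X$. As $2(4N-2M)\ge4N$, there is a block $W$ of size $4N$, with $\|W\|<\ep$, which repairs $b'''$ over $\{x_0\}$, and hence over a closed neighbourhood of $x_0$. Apply Lemma~\ref{lm:marker} to a non-empty $4N$-separated open subset of this neighbourhood. Let $\chi'$ and $\chi''$ be $N$-cutoffs for $K_N$ and $K_N'$, let $\chi'''$ be a $4N$-cutoff for $S$, and put
\[
a=\big(b'+V[\chi'],\ b''+V[\chi''],\ b'''+W[\chi''']\big).
\]
The non-zero summands of $V[\chi']$ have mutually orthogonal domains and mutually orthogonal targets, and likewise for $V[\chi'']$. Hence $\|a-b\|<3\ep$.

Put $Y_k=\bigcup_{0\le j<k}\alpha^jS$. We claim that for each $k\ge4N$ there is a constant $C_k$ with
\[
\big\|\xi|_{Y_k}\big\|\le C_k\|a(x)\xi\|,\qquad x\in X,\ \xi\in H_x.
\]
Since $Y_k=X$ for large $k$, this will finish the proof. For $k=4N$ the claim follows from \eqref{eq:repair}. Suppose that it holds for $k$, and let $x\in Y_{k+1}\setminus Y_k$. Then $\alpha^{-k}x\in S$, and $\alpha^ix\notin S$ for $-k<i\le0$. By Lemma~\ref{lm:marker} there is $j$ with $-2N<j\le-N$ and $\alpha^jx\in K_N\cup K_N'$, say $\alpha^jx\in K_N$. We then have
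\[
\big((b'+V[\chi'])(x)\xi\big)\big|_{[j,j+N-M)}=V(\alpha^jx)\,\xi|_{[j+N,j+2N)}+(b'(x)\xi)|_{[j,j+N-M)}.
\]
The interval $[j+N,j+2N)$ contains $0$, the map $V$ is uniformly bounded below, and the last term depends only on $\xi|_I$, where $I=[-3N,-1]$. It follows that
\[
\big\|\xi|_{\{0\}}\big\|\le C\big(\|(a(x)\xi)|_I\|+\|\xi|_I\|\big),
\]
with $C$ independent of $x$ and $\xi$. Moreover, $\alpha^ix\in Y_k$ for all $i\in I$. Apply this estimate at every point of a given orbit which lies in $Y_{k+1}\setminus Y_k$, and add the squares. Each index occurs at most $3N$ times on the right, and we obtain the claim for $k+1$.
\end{proof}

\noindent We turn to the lower bounds. The next lemma is the construction of \cite[Proposition 3.5]{LW} and \cite{GK}, arranged so that the frozen coordinates are sparse at every distance from the origin. The shift on $Q^\Z$ is given by $(\alpha x)_j=x_{j+1}$.

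\begin{lemma}\label{lm:subshift}
Let $Q$ be a non-empty compact metric space, and let $\delta>0$. There are a minimal subshift $X\subseteq Q^\Z$, a set $J\subseteq\Z$ and a point $y\in X$ such that $X$ contains every sequence which agrees with $y$ outside $J$, and
\[
\big|[0,j)\setminus J\big|\le\delta j,\qquad\big|[-j,0)\setminus J\big|\le\delta j,\qquad j\ge1.
\]
\end{lemma}

\begin{proof}
We construct integers $p_k$ and sets $Z_1\supseteq Z_2\supseteq\cdots$, where $Z_k$ consists of the sequences which take prescribed $p_k$-periodic values outside a $p_k$-periodic set $J_k$. Start with $p_1=1$ and $J_1=\Z$.

Given $Z_k$, choose finitely many restrictions of its elements to $[-kp_k,kp_k)$ which are $1/k$-dense among all such restrictions, in the supremum metric. Concatenate them into a word of length $\ell$. Let $p=p_{k+1}$ be an even multiple of $p_k$ with $p\ge4\ell$ and $5\ell/p\le2^{-k}\delta$. Let $Z_{k+1}$ consist of the sequences in $Z_k$ which carry this word on each of the intervals $[p/2,p/2+\ell)+ip$, $i\in\Z$. The word agrees there with the values already prescribed, because all its pieces begin at multiples of $p_k$. These intervals miss $[0,j)$ and $[-j,0)$ if $j\le p/4$. For larger $j$ they meet each of them in at most $\ell(j/p+1)\le2^{-k}\delta j$ points.

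Put $J=\bigcap_kJ_k$ and $X=\bigcap_k\bigcup_{0\le i<p_k}\alpha^iZ_k$, and take $y\in\bigcap_kZ_k$. Only minimality remains to be checked. Let $x,x'\in X$. The restriction of $x$ to $[-(k-1)p_k,(k-1)p_k)$ is within $1/k$ of a subword of the word chosen at step $k$, and that word occurs in $x'$. As $k$ is arbitrary, $x$ lies in the orbit closure of $x'$.
\end{proof}

\begin{proposition}\label{prop:euler}
For each $d\ge2$ there is an infinite minimal subshift $X\subseteq(\CP^d)^\Z$ such that $\sr(A(\alpha,L))\ge d$, where $L(x)$ is the line $x_0\subseteq\CC^{d+1}$.
\end{proposition}

\begin{proof}
Put $n=d-1$, and apply Lemma~\ref{lm:subshift} with $Q=\CP^d$ and $\delta=1/(2d)$. Choose $c\in J$ with $c\ge2d$, and put $J'=J\setminus\{c\}$. Each of $[0,j)$ and $[-j,0)$ has at most $j/d$ points outside $J'$, so
\begin{equation}\label{eq:hall}
d\,\big|J'\cap[0,j)\big|\ge nj,\qquad d\,\big|J'\cap[-j,0)\big|\ge nj,\qquad j\ge1.
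\end{equation}
Embed the closed unit ball $D$ of $\CC^n$ in $Q$, and extend the identity map of $D$ to a continuous map $f_0\colon Q\to\CC^n$. Define $f\in C(X)^n\subseteq A(\alpha,L)^n$ by $f(x)=f_0(x_c)$.

Suppose that $\sr(A(\alpha,L))\le n$. Then there is $b\in\Lg_n(A(\alpha,L))$, of some finite width $M$, with $\|b-f\|<1$. Put $B=Q^{J'\cap[-M,M)}$. We embed $D\times B$ in $X$ by placing $D$ in the coordinate $c$ and taking all the unused coordinates from $y$. Applying $b(x)$ to the unit vector $1\in L_0(x)$ gives a nowhere vanishing section $(g,s)$, over $D\times B$, of the bundle
\[
\CC^n\oplus\zeta,\qquad\zeta=\Big(\bigoplus_{0<|j|\le M}L_j\Big)^{n},
\]
and $|g(z,\beta)-z|<1$ for all $(z,\beta)\in D\times B$. The straight line from $(g,s)$ to the section $(z,0)$ has no zeros over $\partial D\times B$. The two sections therefore pull the Thom class back to the same element of $H^*(D\times B,\partial D\times B;\Z)$. For the first section this element is zero. For the second it is the product of a generator of $H^{2n}(D,\partial D)$ with the Euler class $e(\zeta)\in H^*(D\times B)=H^*(B)$. Hence $e(\zeta)=0$.

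On the other hand, let $h_i$ be the first Chern class of the line bundle $x\mapsto x_i$ over $D\times B$, for $-M\le i<M$. Then $h_i=0$ for $i\notin J'$, while $H^*(B)$ is the polynomial ring in the remaining $h_i$ modulo the relations $h_i^{d+1}=0$. We have
\[
e(\zeta)=\pm\prod_{j=1}^M(h_0+\cdots+h_{j-1})^n\ \prod_{j=1}^M(h_{-1}+\cdots+h_{-j})^n.
\]
Go through the $nM$ linear factors of the first product in order of increasing $j$. From each, select $h_i$, where $i\ge0$ is the least element of $J'$ which has so far been selected fewer than $d$ times. By \eqref{eq:hall} we always have $i<j$, so $h_i$ does occur in the factor. Treat the second product in the same way. The result is a monomial in which no exponent exceeds $d$. It cannot cancel, since both products have non-negative coefficients. Thus $e(\zeta)\ne0$, a contradiction.
\end{proof}

\noindent For the untwisted examples we need a Borsuk--Ulam theorem with parameters. For an odd prime $p$, let $E=\{v\in\R^{\Z/p}:\sum_jv_j=0\}$, with $\Z/p$ acting by cyclic shifts. Let $D^m$ be the closed unit ball of $\R^m$, with the trivial action.

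\begin{lemma}\label{lm:BU}
Let $k,m\ge1$, and let $\Sigma$ be the unit sphere of $E^k$. Let $F\colon\Sigma\times D^m\to E^{k-1}$ and $g\colon\Sigma\times D^m\to\R^m$ be continuous and equivariant, and suppose that $|g(v,t)-t|<1$ everywhere. Then $F$ and $g$ have a common zero.
\end{lemma}

\begin{proof}
Let $B$ be the unit ball of $E^k$, and define $\Phi\colon B\times D^m\to E^{k-1}\oplus\R^m\subseteq E^k\oplus\R^m$ by
\[
\Phi(\rho v,t)=\big(\rho F(v,t),\ (1-\rho)t+\rho g(v,t)\big),\qquad v\in\Sigma,\ 0\le\rho\le1.
\]
If there is no common zero, then $\Phi$ does not vanish on the boundary of $B\times D^m$. It then induces an equivariant self-map $\phi$ of the unit sphere of $E^k\oplus\R^m$, which is the identity on the fixed sphere $S^{m-1}$. As $\phi$ is not surjective, it has degree $0$, and so its Lefschetz number is $1$.

The Lefschetz number of a $\Z/p$-equivariant map is congruent modulo $p$ to that of its restriction to the fixed set, because free orbits of simplices contribute multiples of $p$ to the traces on simplicial chains. The restriction has Lefschetz number $\chi(S^{m-1})\in\{0,2\}$, and we have a contradiction.
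\end{proof}

\noindent We now describe the variant of the construction in \cite{TTY} that we need. Fix $m\ge1$, and put $k=2m+2$. Let $R\subseteq\R^k/\Z^k$ be the image of the Euclidean sphere of radius $1/4$ about the origin. For $q\ge1$, consider the subshift
\[
X_q=\big\{x\in(\R^k/\Z^k)^\Z:x_{j+q!}-x_j\in R\text{ for all }j\in\Z\big\}.
\]
Define $(\pi_qx)_j=\sum_{i=0}^qx_{j+i\cdot q!}$. The map $\pi_q$ takes $(\R^k/\Z^k)^\Z$ onto itself, as one sees by solving the recursion in both directions, and
\[
(\pi_qx)_{j+q!}-(\pi_qx)_j=x_{j+(q+1)!}-x_j.
\]
Hence $\pi_q$ restricts to an equivariant surjection $X_{q+1}\to X_q$. Since $0\notin R$, no point of $X_q$ has a period dividing $q!$. The system
\[
\Omega_m=D^m\times\varprojlim X_q,
\]
with the trivial action on $D^m$, therefore has no periodic points. Put $A_m=C(\Omega_m)\rtimes\Z$, and let $t_1,\dots,t_m\in A_m$ be the coordinate functions of $D^m$.

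\begin{proposition}\label{prop:character}
For any self-adjoint elements $a_1,\dots,a_m\in A_m$, the \Cs{} generated by $1,a_1,\dots,a_m$ has a character. If $\|a_l-t_l\|<m^{-1/2}$ for all $l$, then it has a character which vanishes at every $a_l$.
\end{proposition}

\begin{proof}
It suffices to find a state $\omega$ on $A_m$ with $\omega(a_l^2)=\omega(a_l)^2$ for all $l$, and with $\omega(a_l)=0$ in the second case. These conditions pass to limits, by compactness of the state space. The algebras $C(D^m\times X_q)\rtimes\Z$ form an increasing sequence of unital subalgebras of $A_m$ with dense union, and their states extend to $A_m$. So we may work in one of them, and we may assume that each $a_l$ is a finite sum $\sum_if_{l,i}u^i$, where $f_{l,i}\in C(D^m\times X_q)$ and $u$ is the canonical unitary.

Choose an odd prime $p>q$. View $v\in\Sigma\subseteq E^k$ as a $p$-periodic sequence in $\R^k$, and put
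\[
\sigma(v)=\big(|v_{j+q!}-v_j|\big)_{j\in\Z/p}\in\R^{\Z/p}.
\]
As $v$ is not constant and $q!$ generates $\Z/p$, we have $\sigma(v)\ne0$. Let $F_0(v)\in E$ be the orthogonal projection of $\sigma(v)$ onto $E$, and let $P=F_0^{-1}(0)$. For $v\in P$, all entries of $\sigma(v)$ are equal to the same number $s(v)>0$. Thus
\[
x(v)=v/(4s(v))\pmod{\Z^k}
\]
is a $p$-periodic point of $X_q$, which depends continuously and equivariantly on $v\in P$.

For $(v,t)\in P\times D^m$, let $\pi_{v,t}$ be the representation on $\CC^{\Z/p}$ in which a function $f$ acts diagonally with entries $f(t,\alpha^jx(v))$, and $u$ acts as the cyclic shift. The vector $\mathbf 1=(1,\dots,1)$ is fixed by $u$, so
\[
\pi_{v,t}(a_l)\mathbf 1=\Big(\sum_if_{l,i}(t,\alpha^jx(v))\Big)_{j\in\Z/p}
\]
is an equivariant function of $(v,t)$. Write it as $g_l(v,t)\mathbf 1+F_l(v,t)$ with $F_l(v,t)\in E\otimes\CC\cong E^2$. Then $g_l(v,t)=p^{-1}\langle\pi_{v,t}(a_l)\mathbf 1,\mathbf 1\rangle$ is real, and it differs from the $l$th coordinate of $t$ by at most $\|a_l-t_l\|$.

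Suppose that $\|a_l-t_l\|<m^{-1/2}$ for all $l$. By Tietze's theorem and averaging over $\Z/p$, the maps $F_1,\dots,F_m$ and $g=(g_1,\dots,g_m)$ extend equivariantly to $\Sigma\times D^m$, with $|g(v,t)-t|<1$. The map $F=(F_0,F_1,\dots,F_m)$ takes values in $E^{2m+1}=E^{k-1}$, so Lemma~\ref{lm:BU} provides a common zero $(v,t)$ of $F$ and $g$. Then $v\in P$ and $\pi_{v,t}(a_l)\mathbf 1=0$ for all $l$. For general $a_l$, use the lemma with the same $F$ and with the map $(v,t)\mapsto t$ in place of $g$. It provides $(v,t)\in P\times D^m$ such that $\mathbf 1$ is an eigenvector of every $\pi_{v,t}(a_l)$. In both cases the vector state of $p^{-1/2}\mathbf 1$ has the required properties.
\end{proof}

\noindent We can now collect our results.

\begin{theorem}\label{th:main}
The stable ranks of the simple \Cs s $A(\alpha,L)$, where $\alpha$ is a minimal homeomorphism of an infinite compact metrizable space and $L$ is a line bundle, are exactly the positive integers. Without minimality the value $\infty$ occurs, even for a free action and a trivial bundle. More precisely:
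\begin{enumerate}
\item[\rm(i)] If $\alpha$ is a minimal homeomorphism of an infinite compact metrizable space $X$, and $L$ embeds in $X\times\CC^r$, then
\[
\sr(A(\alpha,L))\le\min\Big\{\Big\lfloor\frac{\mdim(\alpha)}2\Big\rfloor+2,\ 4r+2\Big\}.
\]
\item[\rm(ii)] For every integer $n\ge2$ there are such $\alpha$ and $L$ with
\[
\sr(A(\alpha,L))=\Big\lfloor\frac{\mdim(\alpha)}2\Big\rfloor+2=n.
\]
\item[\rm(iii)] There is a homeomorphism of a compact metrizable space $X$, without periodic points, such that
\[
\sr(C(X)\rtimes\Z)=\rr(C(X)\rtimes\Z)=\infty.
\]
Every finitely generated unital \cstar-subalgebra of $C(X)\rtimes\Z$ has a non-zero finite dimensional representation, while $C(X)\rtimes\Z$ has none. In particular, $C(X)\rtimes\Z$ is not finitely generated.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) is contained in Propositions~\ref{prop:mdim} and \ref{prop:finite}. The value $1$ is attained when $L$ is trivial \cite{Putnam,AL}.

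For (ii), put $d=3n-4$, and let $(\alpha,L)$ be the tower of height $3$ over the system of Proposition~\ref{prop:euler}. It is minimal, and $\mdim(\alpha)\le2d/3<2(n-1)$. By \eqref{eq:ranks} and (i),
\[
n=\Big\lceil\frac{d-1}3\Big\rceil+1\le\sr(A(\alpha,L))\le\Big\lfloor\frac{\mdim(\alpha)}2\Big\rfloor+2\le n.
\]

For (iii), let $T_i$ be the untwisted tower of height $2^i$ over $\Omega_{i\cdot4^i}$, for $i\ge1$. Let $T$ be the disjoint union of the $T_i$, with homeomorphism $\beta$, and let $T\cup\{\infty\}$ be its one-point compactification. Let $h(z)$ be the level of $z\in T$, regarded as an element of the group $\Z_2$ of $2$-adic integers. Then
\[
X=\{(z,h(z)):z\in T\}\ \cup\ \big(\{\infty\}\times\Z_2\big)
\]
is a closed subset of $(T\cup\{\infty\})\times\Z_2$. Define $\alpha(z,h(z))=(\beta z,h(\beta z))$ and $\alpha(\infty,w)=(\infty,w+1)$. This bijection is continuous, because $h(\beta z)\equiv h(z)+1\pmod{2^i}$ for $z\in T_i$. It has no periodic points. A non-zero finite dimensional representation of $A=C(X)\rtimes_\alpha\Z$ would give a non-empty finite invariant subset of $X$, so $A$ has no such representation.

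Fix $i$, and put $N=2^i$ and $m=iN^2$. As $T_i$ is a closed invariant subset of $X$, the algebra $M_N(A_m)$ is a quotient of $A$. The first column of a self-adjoint element of $M_N(A_m)$ is described by $2N-1$ self-adjoint elements of $A_m$, namely its first entry and the real and imaginary parts of the other entries. Since $i(2N-1)\le m$, we can choose self-adjoint $y_1,\dots,y_i\in M_N(A_m)$ whose first columns are described by $i(2N-1)$ distinct elements among $t_1,\dots,t_m$.

Let $y_1',\dots,y_i'$ be self-adjoint, with $\|y_l'-y_l\|<m^{-1/2}$. By Proposition~\ref{prop:character} there is a state $\omega$ on $A_m$ such that $\omega(a^*a)=0$ for every entry $a$ of the first column of every $y_l'$. Composing $\omega$ with compression to the upper left corner gives a state on $M_N(A_m)$ which vanishes at $\sum_l(y_l')^2$, so this element is not invertible. Hence $\rr(A)\ge\rr(M_N(A_m))\ge i$. As $i$ was arbitrary, $\rr(A)=\infty$, and then $\sr(A)=\infty$ by \eqref{eq:ranks}.

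Finally, let $B\subseteq A$ be generated by the unit and $i$ self-adjoint elements. The images of these elements in $M_N(A_m)$ are described by $iN^2=m$ self-adjoint elements of $A_m$. By Proposition~\ref{prop:character}, the image of $B$ lies in $M_N(C)$ for a unital subalgebra $C\subseteq A_m$ which has a character. Thus $B$ has a unital representation of dimension $N$.
\end{proof}

\noindent Farah and R\o rdam \cite{FR} proved that each finite value of the stable rank is axiomatizable and is preserved by small Kadison--Kastler perturbations. For $\alpha$ and $L$ as in (ii), the algebras $A(\alpha,L)$ and $C(X)\rtimes_\alpha\Z$ come from the same groupoid but have stable ranks $n$ and $1$. They are therefore not elementarily equivalent, and they cannot be represented arbitrarily close to each other.

Our examples do not address the conjecture that untwisted crossed products by free minimal actions of amenable groups have stable rank one. We also leave open whether the marker property alone, without minimality or finite mean dimension, forces the stable rank to be finite.

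\end{document}
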